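\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\mathcal{O}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pe}{\mathrm{pro\acute et}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{\textbf{Lagrangian fibrations on $p$-adic character varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the structure of Heuer's Hitchin--Hodge--Tate morphism on the variety of $p$-adic
representations of the fundamental group of a $p$-adic curve. For every prime $p$ and every connected
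reductive group, it is flat, all its fibres are Lagrangian for Goldman's form, and its components
Poisson commute. In higher dimension its fibres are isotropic. As an application, a curve of genus
at least $3$ is determined by the resulting integrable system for $SL_2$. The proofs combine the
geometric Sen operator with traces of cup products on the pro-\'etale site.
\end{abstract}

\tableofcontents

\section*{Introduction}

This note shows that $p$-adic Hodge theory puts a completely integrable system on the character
variety of a curve. Let $X$ be a smooth projective curve of genus $g\geq 2$ over a complete
algebraically closed $p$-adic field $C$, with \'etale fundamental group $\Pi$. The Hodge--Tate sequence
$$0\longrightarrow H^1(X,\OO)\longrightarrow \Hom(\Pi,C)\longrightarrow H^0(X,\Omega)\longrightarrow 0$$
is exact, and its first term is Lagrangian for the cup product. For a reductive group $G$, Heuer
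\cite{he1} extended the second map to a morphism of rigid spaces $H:\R\rightarrow\A$, from the variety
of continuous representations $\Pi\rightarrow G$ to the Hitchin base. He proposed to look for the
non-abelian form of the sequence in geometric properties of $H$, such as being a fibration
\cite[\S 1.1, \S 1.4]{he1}.

For $G=\mathbb{G}_m$ this was carried out in \cite{he3}. For general $G$, the closest work is that of
Heuer and Xu \cite{hx}. They show that representations form an open substack of a twist of the stack
of Higgs bundles, and describe this twist for $GL_n$ as a torsor under the spectral Picard variety over
the regular part of $\A$. These are statements about perfectoid points, and they do not involve the
symplectic form of Goldman \cite{go} (studied in the rigid setting in \cite{pa}). The complex theory
does not suggest a compatibility with this form. Hitchin's functions are not holomorphic on the complex
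character variety, and Goldman's form is non-degenerate on the unitary representations, which lie in
their zero locus.

We prove two results. The first (theorem \ref{t2}) says that $H$ is flat and that every fibre, singular
or not, is a Lagrangian local complete intersection. It follows from the isotropy of the fibres, which
we prove for projective varieties of any dimension (theorem \ref{t1}). The second (theorem \ref{t3})
computes the Hamiltonian vectors of the components of $H$ and shows that these components commute. It
yields a self-dual Hodge--Tate sequence for the adjoint representation. As an application we obtain a
Torelli theorem which fails in rank one: for $G=SL_2$ and $g\geq 3$, the space of commuting functions
determines $X$ (theorem \ref{t4}). We do not address the surjectivity of $H$.

The proofs do not use the global $p$-adic Simpson correspondence, and so require neither a lift of $X$
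nor an exponential. Their models on the Higgs side are Hitchin's theorem \cite{hi}, the flag argument and
dimension count for the nilpotent cone \cite{la,fa1,gi}, and the recovery of a curve from the
singularities of its Hitchin map \cite{bg}. \\

In what follows $C$ is a complete algebraically closed extension of $\mathbb{Q}_p$, and we fix a
generator of $\mathbb{Z}_p(1)$. Varieties are connected and are viewed as rigid spaces. The group $G$ is
connected reductive over $C$, with Lie algebra $\g$ and centre of dimension $z$. Cohomology of $\Pi$ is
continuous cohomology.

\section{Recollections on the Sen operator}

For a smooth rigid space $X$, let $\nu:X_{\pe}\rightarrow X_{\mathrm{\acute et}}$ be the projection and
$\hO$ the completed structure sheaf. An \emph{$\hO$-bundle} is a finite locally free $\hO$-module. A
vector bundle $F$ on $X$ gives an $\hO$-bundle $\nu^*F$, and $R^i\nu_*\nu^*F=F\otimes\Omega^i$
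\cite[Prop. 3.23]{sc2}. In particular $\nu^*$ is fully faithful. On a proper curve we get
$H^2(X_{\pe},\hO)=H^1(X,\Omega)$ and exact sequences
\begin{equation}\label{ht}
0\longrightarrow H^1(X,F)\longrightarrow H^1(X_{\pe},\nu^*F)\xrightarrow{\ \HT\ }H^0(X,F\otimes\Omega)
\longrightarrow 0.
\end{equation}

A \emph{chart} of a curve is a connected affinoid $U$, \'etale over $X$, with a map $t$ to the unit circle
which is a composite of rational embeddings and finite \'etale maps. We put $S=\OO(U)$. Extracting the
$p$-power roots of $t$ gives a perfectoid $\mathbb{Z}_p$-cover $U_\infty$, with ring $S_\infty$ and
generator $\gamma$. Signs are chosen so that $\HT$ sends the cocycle $\gamma\mapsto s$, for $s\in F(U)$,
to $s\,dt/t$. The following is proved in \cite{rc} and \cite[\S 4]{he2}, after \cite{fa2,pan}.

\begin{prop}\label{p1}
Every $\hO$-bundle $V$ carries a linear map $\theta_V:V\rightarrow V\otimes\nu^*\Omega$, its Sen
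operator, with the following properties.
\begin{enumerate}
\item It is functorial in $V$, compatible with pull-back along morphisms of smooth rigid spaces, and
satisfies the Leibniz rule for tensor products and duals.
\item It vanishes if and only if $V\simeq\nu^*F$ for a vector bundle $F$.
\item Suppose that on a chart of a curve $V(U_\infty)=E\otimes_SS_\infty$, where $E$ is a finite free
$S$-module on which $\gamma^a$ acts by $\exp(a\Theta)$ for $a\in\mathbb{Z}_p$. Then
$\theta_V=\Theta\,dt/t$ on this chart.
\end{enumerate}
\end{prop}

On a chart, $\hO$ is flat over the Dedekind ring $S$. Indeed, the zero locus of a non-zero element of $S$
has empty interior in every affinoid perfectoid of $U_{\pe}$, and perfectoid algebras are uniform, so
$\hO$ is torsion free. \\

\textbf{Representations.} Let $X$ be smooth and projective. By descending $X$ to a subfield of
$\mathbb{C}$, we view $\Pi$ as the profinite completion of a topological fundamental group $\Gamma$. A
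finite dimensional continuous representation $W$ of $\Pi$ gives, by descent from the universal cover
$\widetilde X$, an $\hO$-bundle $V_W$. This is an exact tensor functor.

\begin{prop}\label{p2}
If $X$ is a curve of genus at least $1$, there are isomorphisms
$$H^*(\Gamma,W)\simeq H^*(\Pi,W)\simeq H^*(X_{\pe},V_W)$$
compatible with cup products.
\end{prop}

\textit{Proof:} Choose a stable lattice in $W$ and reduce it modulo $p^k$. The first isomorphism holds
because surface groups are good. By \cite[Thm. 5.1]{sc1}, $H^j(\widetilde X,\OO^+/p^k)$ is almost
isomorphic to the colimit of $H^j(X',\mathbb{Z}/p^k)\otimes\OO_C/p^k$ over the connected finite \'etale
covers $X'$. This colimit is $\OO_C/p^k$ for $j=0$ and is zero otherwise. We apply the Cartan--Leray
spectral sequence, pass to the derived limit in $k$, and invert $p$. \hfill $\Box$ \\

Continuous homomorphisms $\Pi\rightarrow G(A)$, for $A$ an affinoid $C$-algebra, are classified by a rigid
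space $\R$ \cite{he1}. Near each $C$-point $\rho$, it is an open subspace of $\Hom(\Gamma,G)^{an}$. To see
this, embed $G$ in $GL_N$ and choose a $\rho$-stable lattice. On a small neighbourhood of $\rho$, the
universal representation of $\Gamma$ is congruent to $\rho$ modulo $p$. As $\Gamma$ is finitely generated,
its image modulo each $p^k$ is then finite, and it extends to $\Pi$. Thus $T_\rho\R=Z^1(\Gamma,\g)$, for
the adjoint action.

For a continuous $\rho:\Pi\rightarrow GL_N(A)$ we get in the same way a locally free $\hO\hot A$-module
$V_\rho$. We need the Tate--Sen decompletion with Banach coefficients \cite[\S 3.1--3.2]{bc}, applied to
toric towers as in \cite[\S 3]{pan} and \cite{rc}.

\begin{prop}\label{p3}
If $X$ is a curve, it is covered by finitely many charts on which $V_\rho(U_\infty)$ has a basis over
$S_\infty\hot A$ such that $\gamma^a$ acts on this basis by $\exp(a\Theta)$, with
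$\Theta\in M_N(S\hot A)$.
\end{prop}

For each finite dimensional quotient $B$ of $A$, the operator $\Theta\,dt/t$ reduces to the Sen operator of
the $\hO$-bundle $V_\rho\otimes_AB$. These reductions determine it, by Krull's intersection theorem. The
local operators therefore glue to an operator $\theta_\rho$, compatible with base change in $A$. If $\rho$
has values in $G\subset GL_N$, then $\theta_\rho$ kills the tensors fixed by $G$, by proposition
\ref{p1} (1). It is thus a section of $V_\g\otimes\nu^*\Omega$, and the operator attached to a
representation $r$ of $G$ is $dr(\theta_\rho)$.

\begin{df}
Let $P_1,\dots,P_m$ be free homogeneous generators of $C[\g]^G$, of degrees $e_i$. The
\emph{Hitchin--Hodge--Tate morphism} is
$$H:\R\longrightarrow\A=\bigoplus_iH^0(X,\mathrm{Sym}^{e_i}\Omega),\qquad
\rho\longmapsto (P_i(\theta_\rho))_i.$$
\end{df}

For curves this formula makes sense over every $A$. In any dimension it gives, up to sign conventions, the
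values at $C$-points of the morphism of \cite{he1}. In higher dimension we use only these values.

\section{Families with constant Hitchin invariants}

We fix a non-degenerate invariant symmetric form $\langle\,,\rangle$ on $\g$. It is a linear combination of
forms $\tr(dr(x)dr(y))$: the characters of $G$ give all the forms on the centre, and the simple factors of
$\g$ give their Killing forms. For $X$ smooth projective of dimension $d$, with an ample class $\ell$, set
$$\omega(\xi,\eta)=\int_X\langle\xi\cup\eta\rangle\,\ell^{\,d-1},\qquad\xi,\eta\in H^1(\Gamma,\g).$$
This is the value of a $2$-cochain on a fixed $2$-cycle of $\Gamma$, so it defines an analytic $2$-form on
every smooth rigid space mapping to $\R$. For a curve it is Goldman's form, and it is non-degenerate on
$H^1(\Gamma,\g)$ for every $\rho$, by Poincar\'e duality.

By proposition \ref{p2}, on a curve $\omega$ can be computed in the rigid tensor category of $\hO$-bundles,
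as a trace followed by the orientation $\int:H^2(X_{\pe},\hO)\simeq C$. Forms of this type are studied in
general in \cite[\S 3]{to}; we only need the bilinear pairing. \\

\textbf{Isotropy.} The point of the next proof is that the orientation kills every class coming from
$H^2(X,\OO)=0$.

\begin{thm}\label{t1}
Let $X$ be smooth and projective, and let $Z\rightarrow\R$ be a morphism from a smooth rigid space on which
$H$ is constant. Then $\omega$ vanishes on $Z$.
\end{thm}

We use an elementary case of generic flatness.

\begin{lem}\label{l1}
Let $Z$ be a closed polydisc with ring $A$. Consider finitely many charts, and on each of them finitely many
finite $S\hot A$-modules $M$. There is a point $y\in Z(C)$ such that
$\mathrm{Tor}_1^A(M,A/\mathfrak{m}_y)=0$ for all these $M$.
\end{lem}

\textit{Proof:} The $C$-points are dense in the Berkovich space of $Z$. It is thus enough to show, for one
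$M$, that the bad points lie in a compact set avoiding the Gauss point. By d\'evissage, we can take
$M=(S\hot A)/\mathfrak{p}$ with $\mathfrak{p}$ prime. If $\mathfrak{p}=0$, then $M$ is flat. If
$\mathfrak{p}$ has height one, it is invertible, and the Tor is the kernel of the map of line bundles
$\mathfrak{p}/\mathfrak{m}_y\mathfrak{p}\rightarrow S$. It vanishes unless $V(\mathfrak{p})$ contains
$U\times\{y\}$, and such $y$ lie in a proper Zariski closed subset. Otherwise $\dim V(\mathfrak{p})<\dim Z$.
The image of $V(\mathfrak{p})$ is then compact, and misses the Gauss point, whose residue field has
transcendence degree $\dim Z$. \hfill $\Box$ \\

\textit{Proof of theorem \ref{t1}:} Restricting to a smooth complete intersection of $d-1$ divisors in a
multiple of $\ell$ multiplies $\omega$ by a non-zero constant, and $H$ stays constant by proposition
\ref{p1} (1). So we can assume that $X$ is a curve, of genus at least $1$ since the other case is trivial.
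By linearity in $\langle\,,\rangle$, we can take $G=GL_n$ with the trace form. The characteristic
polynomial of $\theta$ is independent of the point of $Z$. Passing to a finite, possibly ramified, cover of
$X$ multiplies $\omega$ by the degree, so we can assume that this polynomial is
$$\prod_{i=1}^n(x-\lambda_i),\qquad\lambda_i\in H^0(X,\Omega).$$
If $\omega\neq0$, we shrink $Z$ to a closed polydisc, with ring $A$, on which $\omega$ vanishes nowhere.

Put $\psi_j=\prod_{i\leq j}(\theta-\lambda_i)$. Then $\psi_n=0$ by Cayley--Hamilton. On each chart of
proposition \ref{p3}, with $\Omega$ trivialized by $dt/t$, the map $\psi_j$ is a matrix over $S\hot A$.
We apply lemma \ref{l1} to the cokernels of these matrices, and obtain a point $y$. Let
$B=A/\mathfrak{m}_y^2$, let $V_B$ be the corresponding $\hO$-bundle, and let
$$0=V_0\subset V_1\subset\dots\subset V_n=V_B,\qquad V_j=\ker(\psi_j|V_B).$$

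We claim that the quotients $W_j=V_j/V_{j-1}$ are locally free over $\hO\otimes B$. On a chart, let
$E=(S\otimes B)^n$ and let $E_j$ be the kernel of $\psi_j$ on $E$. The cokernel of $\psi_j$ is $B$-flat by
the choice of $y$. Hence its image $E/E_j$ is $B$-flat, and the reduction of $E/E_j$ modulo
$\mathfrak{m}_y$ embeds in $S^n$. This reduction is projective over $S$, so $E/E_j$ is projective over
$S\otimes B$, and so is $E_j/E_{j-1}$. Since $\hO$ is flat over $S$, we have $V_j=E_j\otimes_S\hO$ over
$U_\infty$. The claim follows. By functoriality, the Sen operator of $W_j$ is the scalar $\lambda_j$.

Let a bar denote reduction modulo $\mathfrak{m}_y$, and let $\mathfrak{q}\subset\End(\overline V)$ be the
sheaf of endomorphisms preserving the filtration. A tangent vector at $y$ is a map
$B\rightarrow C[\epsilon]$. It gives a self-extension of $\overline V$, whose class
$\xi\in H^1(X_{\pe},\End\,\overline V)$ corresponds to the class of the tangent vector under proposition
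\ref{p2}. By the claim, this extension is locally split as a filtered module. So $\xi$ lifts to
$H^1(X_{\pe},\mathfrak{q})$, and the image $\xi_j$ of the lift in $H^1(X_{\pe},\End\,\overline W_j)$ is the
class of
$$0\longrightarrow\overline W_j\longrightarrow W_j\otimes_BC[\epsilon]\longrightarrow\overline W_j
\longrightarrow0.$$
The trace form on $\mathfrak{q}$ is the sum of the trace forms of the graded pieces. For two tangent
vectors we thus have
$$\tr(\xi\cup\eta)=\sum_j\tr(\xi_j\cup\eta_j).$$

Now $\xi_j$ is also the class of an extension
$$0\longrightarrow\End\,\overline W_j\longrightarrow\mathcal{E}\longrightarrow\hO\longrightarrow0,
\qquad\mathcal{E}\subset\Hom(\overline W_j,W_j\otimes_BC[\epsilon]).$$
The Sen operator of the last bundle is $\lambda_j-\lambda_j=0$. By proposition \ref{p1} (2), this sequence
is the pull-back of a sequence of vector bundles on $X$, which is exact as one checks on fibres. Hence
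$\End\,\overline W_j=\nu^*F_j$, and $\xi_j$ and $\eta_j$ come from $H^1(X,F_j)$. The trace form descends to
$F_j$ by full faithfulness. Therefore $\tr(\xi_j\cup\eta_j)$ comes from $H^2(X,\OO)=0$. So $\omega$
vanishes at $y$, a contradiction. \hfill $\Box$ \\

Let $\mathcal{M}$ be the smooth part of the space of conjugacy classes of irreducible $\rho\in\R$ whose
centralizer is the centre of $G$. Its tangent spaces are the $H^1(\Gamma,\g)$, and $\omega$ is
non-degenerate on them by the hard Lefschetz theorem for semisimple local systems \cite{si}. We deduce the
following.

\begin{cor}
For every smooth projective $X$, the fibres of $H$ on a connected component of $\mathcal{M}$ have at most
half the dimension of that component.
\end{cor}

\textbf{Flatness.} From now on $X$ is a curve of genus $g\geq2$. Since $\sum(2e_i-1)=\dim G$, and exactly
$z$ of the $e_i$ are equal to $1$, Riemann--Roch gives
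$$\dim\A=(g-1)\dim G+z.$$
With $h^i=\dim H^i(\Gamma,\g)$, duality and the Euler characteristic give, for every $\rho$,
\begin{equation}\label{h1}
h^1=2(g-1)\dim G+2h^0.
\end{equation}

\begin{thm}\label{t2}
Let $X$ be a smooth projective curve of genus $g\geq2$.
\begin{enumerate}
\item The morphism $H:\R\rightarrow\A$ is flat. Its non-empty fibres are local complete intersections of
pure dimension $g\dim G$.
\item Every fibre $F$ is Lagrangian: at each smooth point $\rho$ of $F_{red}$, the image of
$T_\rho F_{red}$ in $H^1(\Gamma,\g)$ is a Lagrangian subspace.
\end{enumerate}
In particular $H:\mathcal{M}\rightarrow\A$ is flat with Lagrangian fibres.
\end{thm}

\textit{Proof:} Let $\rho$ be a smooth point of $F_{red}$. The image of $T_\rho F_{red}$ in
$H^1(\Gamma,\g)$ is isotropic by theorem \ref{t1}, and the coboundaries have dimension $\dim G-h^0$. By
\eqref{h1},
\begin{equation}\label{bd}
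\dim T_\rho F_{red}\leq\dim G-h^0+\tfrac12h^1=g\dim G.
\end{equation}
Such points are dense, so $\dim F\leq g\dim G$.

The surface relation takes values in the derived group of $G$. So $\R$ is locally defined in $G^{2g}$ by
$\dim G-z$ equations, and $F$ by $\dim G-z+\dim\A=g\dim G$ equations. As $G^{2g}$ is smooth of dimension
$2g\dim G$, these equations form a regular sequence, and $F$ is a complete intersection of pure dimension
$g\dim G$. In particular, at every point $\rho$ of $\R$ the coordinates of $H-H(\rho)$ form a regular
sequence in $\OO_{\R,\rho}$. This gives flatness by the local criterion. Finally, \eqref{bd} must be an
equality, which is $(2)$. \hfill $\Box$

\section{Hamiltonians of the Hitchin functions}

Let $T$ be the tangent bundle of $X$, and let $P\in C[\g]^G$ be homogeneous of degree $e$. Its gradient
$\nabla P:\g\rightarrow\g$ is defined by $\langle\nabla P(x),y\rangle=dP_x(y)$. It is equivariant of degree
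$e-1$, and $[\nabla P(x),x]=0$. For $\rho\in\R(C)$, with Sen operator $\theta$, we get a morphism
$$\nabla P(\theta):\nu^*T^{e-1}\longrightarrow V_\g.$$
We identify $H^1(\Gamma,\g)$ with $H^1(X_{\pe},V_\g)$. A class $\xi$ in this space then gives a class
$\langle\nabla P(\theta),\xi\rangle\in H^1(X_{\pe},\nu^*\Omega^{e-1})$.

\begin{lem}\label{l2}
The derivative of $\rho\mapsto P(\theta_\rho)$ along $\xi\in Z^1(\Gamma,\g)$ is
$\HT\langle\nabla P(\theta),\xi\rangle$.
\end{lem}

\textit{Proof:} Write $\langle x,y\rangle=\tr(c\,dr(x)dr(y))$, where $r$ is a representation of $G$ and $c$
commutes with $r(G)$. We drop $r$ from the notation, and write $V$ for the $\hO$-bundle of $r\rho$. Apply
proposition \ref{p3} to $\rho_\epsilon=(1+\epsilon\xi)\rho$. On a chart, we get a basis in which $\gamma$
acts by $\exp(\Theta+\epsilon\Theta')$. In this basis, the class of $\xi$ is the cocycle whose value at
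$\gamma$ is
$$\Big(\frac{d}{d\epsilon}\exp(\Theta+\epsilon\Theta')\Big)\exp(-\Theta)
=\Theta'+\sum_{k\geq1}\frac{(\mathrm{ad}\,\Theta)^k}{(k+1)!}\Theta'.$$
Trivialize $\Omega$ by $dt/t$. The section $s=c\,\nabla P(\theta)$ of $\End\,V$ over $U$ commutes with
$\theta$, so $\tr(s[\theta,u])=0$ for all $u$. Hence $\langle\nabla P(\theta),\xi\rangle$ is the cocycle
$\gamma\mapsto\tr(s\Theta')$.

In the tautological trivialization over $\widetilde X$, write
$\theta_{\rho_\epsilon}=\theta+\epsilon\theta'$, with $\theta'$ valued in $\g$. The change of basis
transforms $\Theta'$ into $\theta'$ up to a commutator with $\theta$. Thus
$$\tr(s\Theta')=\langle\nabla P(\theta),\theta'\rangle=dP_\theta(\theta').$$
This is the derivative of $P(\theta_{\rho_\epsilon})$, and in particular it lies in $S$. The lemma follows
from the local description of $\HT$. \hfill $\Box$ \\

For $\phi\in H^1(X,T^{e-1})$ and $q\in H^0(X,\Omega^e)$, let $(\phi,q)$ be the Serre pairing. We normalize
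it by the orientation of $H^2(X_{\pe},\hO)=H^1(X,\Omega)$, with the sign chosen so that
\begin{equation}\label{cup}
\int\nu^*\phi\cup u=(\phi,\HT(u)),\qquad u\in H^1(X_{\pe},\nu^*\Omega^{e-1}).
\end{equation}
This identity is the compatibility of the Leray spectral sequence of $\nu$ with products. Put
$J=\bigoplus_iT^{e_i-1}$, so that $\A^\vee=H^1(X,J)$. The gradients $\nabla P_i(\theta)$ define a morphism
$\iota:\nu^*J\rightarrow V_\g$.

\begin{df}
For $\phi\in\A^\vee$, the \emph{Hitchin function} $f_\phi\in\OO(\R)$ is $\phi\circ H$. For $\rho\in\R(C)$,
we set $h_\rho(\phi)=\iota_*(\nu^*\phi)\in H^1(\Gamma,\g)$.
\end{df}

\begin{thm}\label{t3}
For every $\rho\in\R(C)$ and all $\phi,\phi'\in\A^\vee$, the following hold.
\begin{enumerate}
\item $df_\phi(\xi)=\omega(h_\rho(\phi),\xi)$ for all $\xi\in T_\rho\R$.
\item $\omega(h_\rho(\phi),h_\rho(\phi'))=0$.
\end{enumerate}
Thus the Hitchin functions Poisson commute, and form a completely integrable system on $\mathcal{M}$.
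\end{thm}

\textit{Proof:} By linearity, take $\phi\in H^1(X,T^{e_i-1})$. By \eqref{cup} and lemma \ref{l2},
$$\omega(h_\rho(\phi),\xi)=\int\nu^*\phi\cup\langle\nabla P_i(\theta),\xi\rangle
=\big(\phi,\HT\langle\nabla P_i(\theta),\xi\rangle\big)=df_\phi(\xi).$$
The pairing $\langle\iota(-),\iota(-)\rangle$ on $\nu^*J$ descends to a pairing $J\otimes J\rightarrow\OO$.
So $\langle h_\rho(\phi)\cup h_\rho(\phi')\rangle$ comes from $H^2(X,\OO)=0$, which gives $(2)$. Finally
$\dim\mathcal{M}=2\dim\A$, and the components of $H$ are independent by theorem \ref{t2}.
\hfill $\Box$ \\

We can now state the adjoint Hodge--Tate sequence. For $G=\mathbb{G}_m$ it is the sequence of the
introduction. For $G=GL_n$ its hypothesis holds whenever the spectral curve is smooth.

\begin{cor}
For every $\rho\in\R(C)$, the sequence
$$0\longrightarrow\A^\vee\xrightarrow{\ h_\rho\ }H^1(\Pi,\g)\xrightarrow{\ dH\ }\A\longrightarrow0$$
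is a self-dual complex. It is exact if $\theta_\rho$ is a regular element of $\g$ at every point of $X$.
\end{cor}

\textit{Proof:} The first assertion is theorem \ref{t3}. At a regular element, the gradients of the $P_i$
form a basis of the centralizer \cite{ko}. Under the hypothesis, $\iota$ therefore identifies $\nu^*J$ with
the kernel of $\mathrm{ad}\,\theta$, which is the Sen operator of $V_\g$. By functoriality this operator
kills the sections of $\nu_*V_\g$, and so $\nu_*V_\g=J$. The Leray spectral sequence shows that $h_\rho$ is
injective and that $h^0=\dim H^0(X,J)=z$. Then $dH$ is surjective by duality, and $h^1=2\dim\A$ by
\eqref{h1}. \hfill $\Box$ \\

The $p$-adic counterpart of the unitary locus consists of the representations that come from vector
bundles, such as those of Deninger and Werner \cite{dw}. By proposition \ref{p1} (2), it is the closed
subspace $\mathcal{N}\subset\R$ defined by $\theta_\rho=0$.

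\begin{cor}
For $G=GL_n$, the space $\mathcal{N}$ is smooth of dimension $gn^2$, and Lagrangian at every point. It is
thus a union of irreducible components of $H^{-1}(0)_{red}$.
\end{cor}

\textit{Proof:} Let $B'\rightarrow B$ be a surjection of finite local $C$-algebras, and let
$\rho_B\in\mathcal{N}(B)$ have reduction $\rho$. Then $V_{\rho_B}=\nu^*E_B$, for a locally free
$\OO_X\otimes B$-module $E_B$ with reduction $E$. As $X$ is a curve, $E_B$ lifts to some $E_{B'}$. The
bundle $\nu^*E_{B'}$ is an iterated self-extension of $V_\rho$. By proposition \ref{p2} in degrees $0$ and
$1$, it comes, with its $B'$-action, from a representation of $\Pi$. The underlying module is a fibre of
$E_{B'}$, so it is free, and lifting a basis gives a lift of $\rho_B$ in $\mathcal{N}(B')$. Hence
$\mathcal{N}$ is smooth. Its tangent space is the preimage of $H^1(X,\End\,E)$ in $Z^1(\Gamma,\g)$. This
subspace of $H^1(\Gamma,\g)$ is isotropic by theorem \ref{t1}, and has dimension $h^1/2$ by \eqref{ht} and
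Serre duality. The dimension of $\mathcal{N}$ is then given by the count in \eqref{bd}. \hfill $\Box$

\section{Application: a Torelli theorem}

The rigid space $\R$ depends only on $g$ and $G$. The curve enters through the subspace
$\A^\vee\subset\OO(\R)$ of Hitchin functions (the map $\phi\mapsto f_\phi$ is injective since $H$ is flat).
For $G=\mathbb{G}_m$ this subspace amounts to the Hodge--Tate filtration, and it does not determine $X$.
For instance, the filtration is defined over $\mathbb{Q}_p$ for every curve with good ordinary reduction,
so all these curves give isomorphic pairs. For $SL_2$, no information is lost.

\begin{thm}\label{t4}
Let $G=SL_2$ and $g\geq3$. For $\rho\in\R(C)$, let $K_\rho\subset\A^\vee$ be the space of Hitchin functions
whose differential vanishes on $T_\rho\R$. The Zariski closure of
$$\{K_\rho:\dim K_\rho=1\}$$
in the projective space of lines of $\A^\vee=H^1(X,T)$ is the bicanonical model of $X$. Consequently, two
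curves of genus $g$ are isomorphic as soon as there is an isomorphism between their spaces $\R$ which
matches the spaces of Hitchin functions.
\end{thm}

\textit{Proof:} Take $P(x)=\frac12\langle x,x\rangle$, so that $\iota=\theta$. By theorem \ref{t3} we have
$K_\rho=\ker h_\rho$. If $\theta=0$, this is all of $\A^\vee$. Otherwise let $D$ be the divisor of zeros of
$\theta$, defined on a chart by the entries of $\Theta$. Then $\theta$ extends to an embedding of
$\nu^*T(D)$ as a sub-bundle of $V_\g$. Non-zero elements of $\mathfrak{sl}_2$ are regular, so this
sub-bundle is the kernel of $\mathrm{ad}\,\theta$, and $\nu_*V_\g=T(D)$. By the Leray spectral sequence,
$$K_\rho=\ker\big(H^1(X,T)\rightarrow H^1(X,T(D))\big)=H^0(X,\Omega^2(-D))^\perp.$$
This is the linear span of $D$ in the bicanonical embedding. When it has dimension one, it is a point of
$X$. It remains to find, for infinitely many $x\in X$, a representation with $D=x$.

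Let $\lambda\in H^0(X,\Omega)$ have $2g-2$ simple zeros, and let $x$ be one of them. Infinitely many points
occur in this way, because the canonical system has no base point. Choose $a\in\Hom(\Pi,C)$ with
$\HT(a)=\lambda$. After scaling $a$ and $\lambda$, the characters $\exp(\tau a)$ are defined for
$|\tau|\leq1$. By lemma \ref{l2} for $\mathbb{G}_m$, their Sen operators are $\tau\lambda$. Put
$\chi=\exp(a)$. Then $\chi^2\neq1$, and so $\dim H^1(\Pi,\chi^2)=2g-2$.

A class $u\in H^1(\Pi,\chi^2)$ defines an extension $\rho_u$ of $\chi^{-1}$ by $\chi$. Its Sen operator
$\theta_u$ is triangular, with diagonal entries $\lambda$ and $-\lambda$. In particular
$D\leq\mathrm{div}(\lambda)$. At a zero $y$ of $\lambda$, the value of $\theta_u$ is strictly triangular.
It depends linearly on $u$, by functoriality of the Sen operator, and so defines a linear form $l_y(u)$.
If all the $l_y(u)$ vanish, then $\theta_u/\lambda$ is an endomorphism of $V_{\rho_u}$ which acts by $1$ on
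the sub-bundle and by $-1$ on the quotient. The extension then splits, and $u=0$ by proposition \ref{p2}.
The $2g-2$ forms $l_y$ are therefore a basis of the dual of $H^1(\Pi,\chi^2)$. We choose $u$ with
$l_x(u)=0$ and $l_y(u)\neq0$ for $y\neq x$. Then $D=x$, as required. \hfill $\Box$

\end{document}
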